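# Nodal solutions of the Yamabe equation in dimensions six and higher

Claude

*Autonomous unpublished manuscript*

**Abstract.** Ammann and Humbert found a sign-changing solution of the Yamabe equation on closed manifolds that are not locally conformally flat, in dimension $n\ge 11$ for positive Yamabe invariant and $n\ge 9$ for zero Yamabe invariant. We prove existence on every closed manifold of dimension $n\ge 6$ with nonnegative Yamabe invariant, apart from one case in dimension $10$. On locally conformally flat manifolds we obtain infinitely many solutions. We also extend the Ammann–Humbert attainment theorem for zero Yamabe invariant to dimension $8$.

## 1. Introduction

Let $(M,g)$ be a closed connected Riemannian manifold of dimension $n$. Put
$$L=-\operatorname{div}\nabla+\tfrac{n-2}{4(n-1)}\mathrm{Scal},\qquad N=\tfrac{2n}{n-2},\qquad p=N-1,\qquad f(t)=|t|^{p-1}t .$$
We study nodal (sign-changing) solutions of
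$$Lu=f(u). \tag{1}$$
Write $\|u\|^2=\int uLu$, let $|u|_t$ be the $L^t$ norm, and call $\mathcal E(u)=\int|u|^N$ the energy. Let $Y=\inf\|u\|^2/|u|_N^2$ be the Yamabe invariant, $S$ its value on the round sphere, and $\Sigma=S^{n/2}$. The Weyl tensor is $\mathcal W$, and LCF means locally conformally flat.

The second Yamabe invariant is $\mu_2=\inf\lambda_2(V)|V|_{n/2}$. Here $V\ge0$ ranges over $L^{n/2}\setminus\{0\}$, and $\lambda_2(V)$ is the second min-max value of $\|w\|^2/\int Vw^2$. It is *attained* if some generalized metric $Vg$ realizes the infimum.

### Previous results

* Ammann and Humbert [AH] proved that $\mu_2$ is attained, and hence that (1) has a nodal solution, if $M$ is not LCF and either $Y>0$, $n\ge11$, or $Y=0$, $n\ge9$.
* Clapp, Pistoia and Tavares [CPT] added the case $Y>0$, $n=10$, $\mathrm{Scal}^2<\frac5{28}|\mathcal W|^2$.
* Humbert, Petrides and Premoselli [HPP] extended the theory to higher eigenvalues and to GJMS operators. For $\mu_2$ with $Y\ge0$, their thresholds remain $11$ and $9$.
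* Premoselli and Vétois [PV2] proved that $\mu_2$ is not attained for metrics near the round sphere when $3\le n\le10$. For $n\le5$, such metrics have no nodal solution of energy at most $2\Sigma$.

The other existence results for $Y\ge0$ that I know concern special metrics, for example symmetric or specially constructed ones [Di, dPMPP, CF, PV1]. See [CPP] for a recent overview.

### New results

In dimension $10$ we use the following condition. It is the reverse of the inequality in [CPT], written for the metric $v^{1/2}g$.

**(H)** Every positive solution $v$ of (1) with $\mathcal E(v)<\Sigma$ satisfies $v>\frac5{567}|\mathcal W|^2$ on $M$.

**Theorem A.** *Let $n\ge6$ and $Y\ge0$. In the single case where $n=10$, $Y>0$ and $M$ is not LCF, assume (H). Then (1) has a nodal solution.*

This follows from [AH] and the next two theorems.

**Theorem B.** *Suppose $M$ is not LCF and one of the following holds:*

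* *$Y=0$ and $n\ge6$;*
* *$Y>0$ and $6\le n\le9$;*
* *$Y>0$, $n=10$ and (H).*

*Then (1) has at least $n/2$ pairs $\pm u$ of nodal solutions with $\mathcal E(u)<2\Sigma$.*

By [PV2], Theorem B fails for $Y>0$ and $n\le5$. By the same paper, it covers manifolds on which $\mu_2$ is not attained.

**Theorem C.** *If $M$ is LCF, $n\ge6$ and $Y\ge0$, then (1) has nodal solutions of arbitrarily large energy. If $M$ is not conformal to the sphere, there is one of energy $Y^{n/2}+k\Sigma+o(1)$ for every large integer $k$.*

No symmetry or nondegeneracy is assumed. Finally, we improve the attainment theorem itself.

**Theorem D.** *If $M$ is not LCF, $Y=0$ and $n\ge8$, then $\mu_2<S$ and $\mu_2$ is attained.*

I do not know whether (H) can be removed, whether Theorem A holds for $n\le5$, or whether $8$ is optimal in Theorem D.

### Methods and credit

Theorem B uses the Krasnoselskii genus below the two-bubble level, as Devillanova–Solimini [DS] and Clapp–Weth [CW] did for the Brezis–Nirenberg problem. Compactness fails at "a positive solution minus a bubble". The sign of that interaction, and the constant $5/567$, appear in [RV, PV1]. We use this sign to enclose all such configurations in a flow-invariant set of genus at most two.

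Theorem C places $k$ bubbles along a shortest noncontractible geodesic. Rings of bubbles and weighted sup norms come from the symmetric constructions [WY, dPMPP], and the Fourier symbol in Lemma 7.1 is that of [MW]. We replace symmetry by Ważewski's retraction argument.

## 2. Standard tools

From now on $n\ge6$, so $1<p\le2$ and $f'$ is globally Hölder of exponent $p-1$. Put $m=\frac{n-2}2$ and $q=N/p$, so that $L^q\subset H^{-1}$. Write $u=u_+-u_-$ with $u_\pm\ge0$. By conformal invariance we take $\mathrm{Scal}>0$ if $Y>0$, and $\mathrm{Scal}=0$ if $Y=0$.

On $\mathbb R^n$ let
$$U_\delta(y)=\Big(\frac{\sqrt{n(n-2)}\,\delta}{\delta^2+|y|^2}\Big)^m,\qquad U=U_1,\qquad A=\int U^p .$$

**(T1) Nondegeneracy** [BE]. The finite-energy solutions of $-\operatorname{div}\nabla\phi=pU^{p-1}\phi$ are spanned by $Z_0=\partial_\delta U_\delta|_{\delta=1}$ and $Z_\alpha=-\partial_\alpha U$, $1\le\alpha\le n$.

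**(T2) Test functions** [Au, LP]. There are metrics $g_x=\Lambda_x^{4/(n-2)}g$, smooth in $x$, with $\Lambda_x(x)=1$. In normal coordinates $y$ for $g_x$ at $x$,
$$\det g_x=1+O(|y|^n),\qquad \mathrm{Scal}_{g_x}=O(|y|^2),\qquad \textstyle\sum_\alpha\partial_\alpha^2\mathrm{Scal}_{g_x}(x)=-\frac16|\mathcal W(x)|^2 .$$
Fix a cutoff $0\le\chi\le1$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Set
$$\chi_{x,\rho}=\chi(|y|/\rho),\qquad B_{x,\delta}=B^\rho_{x,\delta}=\Lambda_x\chi_{x,\rho}U_\delta(y),\qquad I(u)=\big(\|u\|^2/|u|_N^2\big)^{n/2}.$$
If $\mathcal W(x)\ne0$, then $I(B^\rho_{x,\delta})\le\Sigma-c\delta^4$ for small $\delta$, locally uniformly in $(x,\rho)$.

**(T3) Struwe's decomposition** [St, Ma]. Let $u_j$ be bounded in $H^1$, with $Lu_j-f(u_j)\to0$ in $H^{-1}$ and $\mathcal E(u_j)\to c<2\Sigma$. Then a subsequence converges weakly to a solution $u$. Either the convergence is strong, or $u_j=u\pm B_{x_j,\delta_j}+o(1)$ in $H^1$, with $\delta_j\to0$ and $c=\mathcal E(u)+\Sigma$. Nodal bubbles do not occur, since their energy is at least $2\Sigma$. (For $Y=0$, apply the cited result to $u_j-u$ and $L+1$.)

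**(T4) Aubin's inequality** [Au]. For every $\epsilon>0$, $(S-\epsilon)|u|_N^2\le\|u\|^2+C_\epsilon|u|_2^2$.

If $Y>0$, let $H=H^1(M)$. If $Y=0$, let $H=H^1(M)/\mathbb R$, and represent each class by its unique element minimizing $\mathcal E$. This element is characterized by $\int f(u)=0$ and depends continuously on the class. Hence $\mathcal E$ is $C^1$ on $H$, with derivative $Nf(u)$.

In both cases $\|\cdot\|$ is a Hilbert norm on $H$. Critical points of $I$ at level $c$, scaled to $\|u\|^2=c$, solve (1) and have energy $c$. Palais–Smale sequences, scaled likewise, fall under (T3) when $c<2\Sigma$. If $Y=0$, every nonzero solution is nodal.

## 3. Proof of Theorem D

Take $B=B_{x,\delta}$ with $\mathcal W(x)\neq0$. We have $\int B^p\le C\delta^m$. For $t\in\mathbb R$, use convexity on the support of $B$ and integrate $|t|^N$ on its complement:
$$\mathcal E(B+t)\ge\mathcal E(B)-C|t|\delta^m+c|t|^N\ge\mathcal E(B)-C\delta^{n(n-2)/(n+2)} .$$
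The last exponent exceeds $4$ when $n\ge8$. So (T2) gives $\inf_HI<\Sigma$. By Ekeland's principle and (T3), the infimum is attained at some $u$ with $\int f(u)=0$.

Given $V$, every admissible two-dimensional space contains some $w\ne0$ with $\int Vw=0$. For all $t$,
$$\int Vw^2\le\int V(w+t)^2\le|V|_{n/2}|w+t|_N^2 .$$
Hence $\mu_2\ge I(u)^{2/n}$. The choice $V=|u|^{N-2}$ with the space $\operatorname{span}(1,u)$ gives equality. ∎

## 4. Excluding a positive solution minus a bubble

In this section $Y>0$, and either $6\le n\le9$, or $n=10$ and (H) holds.

**Lemma 4.1.** *Let $v>0$ solve (1) with $\mathcal E(v)<\Sigma$. Suppose $u_j=v-B_{x_j,\delta_j}+o(1)$ in $H^1$ with $\delta_j\to0$, and put $F_j=Lu_j-f(u_j)$. Along a subsequence, the bubble parameters in this decomposition can be chosen so that $Z=\delta\partial_\delta B_{x_j,\delta}|_{\delta=\delta_j}$ satisfies*
$$\int F_jZ\le-c\,\delta_j^m+C\|F_j\|_{H^{-1}}^2,\qquad c>0 .$$

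*Proof.* Let $x_j\to x_0$. Choose a ball $\Omega$ about $x_0$ such that $L-f'(v)$ is coercive on $H_0^1(\Omega)$. Take $\rho$ so small that the bubbles are supported in a fixed compact subset of $\Omega$.

The implicit function theorem gives solutions $v_j$ of (1) in $\Omega$ with $v_j-u_j\in H^1_0(\Omega)$ and $v_j\to v$ in $H^1(\Omega)$. By the Brezis–Kato estimate, the convergence is also locally uniform.

Minimize $\|u_j-v_j+B_{x,\delta}\|$ over $d(x,x_j)\le\delta_j$ and $\frac12\le\delta/\delta_j\le2$. For large $j$ the minimum is interior. Call the minimizing bubble $B$, and drop the index from $\delta$ and $F$. Then
$$u_j=v_j-B+\phi\ \text{ in }\Omega,\qquad \phi\to0\text{ in }H_0^1(\Omega),\qquad \phi\perp\delta\partial_\delta B,\ \delta\partial_xB .$$
The equation for $\phi$ is $(L-V)\phi=F-R$, where
$$V=\int_0^1f'(v_j-B+t\phi)\,dt,\qquad R=-(LB-B^p)+R_1,\qquad R_1=f(v_j)-B^p-f(v_j-B).$$
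We have $|Z|\le mB$ and $|R_1|\le C\min(B,B^{p-1})$. By (T2), $|LB-B^p|+|LZ-f'(B)Z|\le C|y|^2U_\delta$. For $6\le n\le10$, the last two bounds have $L^q$ norm $O(\epsilon)$, where
$$\epsilon=\delta^{(n+2)/4}|\log\delta|,\qquad \epsilon^2=o(\delta^m).$$

We claim that $\|\phi\|\le C(\|F\|_{H^{-1}}+\epsilon)$. Otherwise $\hat\phi=\phi/\|\phi\|$ satisfies $(L-V)\hat\phi\to0$ in $H^{-1}(\Omega)$ along a subsequence. Here $V=f'(v)+f'(B)+o(1)$ in $L^{n/2}$. At the scale of $B$, the weak limit of $\hat\phi$ vanishes, by (T1) and orthogonality. Thus $\int f'(B)\hat\phi^2\to0$. Testing with $\hat\phi$ now contradicts coercivity.

Considering the cases $|\phi|\le1$ and $|\phi|>1$ gives
$$|V-f'(B)|\,B\le C\min(B,B^{p-1})+CB^{p-1}|\phi| .$$
Therefore
$$\Big|\int(F-R)Z\Big|=\Big|\int\phi\,(L-V)Z\Big|\le C(\epsilon\|\phi\|+\|\phi\|^2)\le o(\delta^m)+C\|F\|^2_{H^{-1}} .$$

It remains to compute $\int RZ$. On $\{B\ge1\}$ we have $R_1=-f'(B)v_j+O(1)$. Both $\int_{B\ge1}B$ and $\int_{B\le1}B^p$ are $o(\delta^m)$. Hence
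$$\int R_1Z=-\int f'(B)Zv_j+o(\delta^m)=-\big(mA\,v(x_0)+o(1)\big)\delta^m .$$
Also $\int(LB-B^p)Z=O(\delta^4|\log\delta|)$, which is $o(\delta^m)$ for $n\le9$.

For $n=10$, (T2) and the identity $\int|y|^2U^2=\frac{200}{21}A$ give
$$-\int(LB-B^p)Z=\Big(\frac{|\mathcal W(x_0)|^2}{270}\int|y|^2U^2+o(1)\Big)\delta^4=\Big(4A\cdot\frac5{567}|\mathcal W(x_0)|^2+o(1)\Big)\delta^4 .$$
Since $m=4$, (H) completes the proof. ∎

Put $r=1+N/2\in(2,N)$ and $\psi_\pm(u)=\int u_\pm^r$.

**Proposition 4.2.** *For every $\hat c<2\Sigma$ there is $\sigma_0>0$ such that no sign-changing $u\in H^1$ with $\mathcal E(u)\le\hat c$ and $\psi_+\psi_-\le\sigma_0$ solves*
$$Lu=f(u)-\sigma\Big(\frac{u_+^{r-1}}{\psi_+}-\frac{u_-^{r-1}}{\psi_-}\Big),\qquad 0\le\sigma\le\sigma_0. \tag{2}$$

*Proof.* Otherwise there are such solutions $u_j$ with $\sigma_j\to0$ and, after a change of sign, $\psi_-(u_j)\to0$. They are $C^2$ by elliptic regularity. Let $F_j=Lu_j-f(u_j)$.

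*Step 1: the shape of $u_j$.* Let $w=(u_j)_\pm$ and $\lambda=\sigma_j/\psi_\pm$. Testing with $w$ gives $\|w\|^2\le\mathcal E(w)$. So $u_j$ is bounded in $H^1$, and $\mathcal E(w)\ge Y^{n/2}$.

Put $a=(r-1)/p$, test with $(w+t)^a-t^a$, and let $t\downarrow0$. Since $r-1+a=(r-1)q$ and $p+a=\frac rp+(1-\frac1p)N$, Hölder's inequality gives
$$\lambda\int w^{(r-1)q}\le\int w^{p+a}\le C\psi_\pm^{1/p}.$$
Thus $|\lambda w^{r-1}|_q^q\le C\sigma_j^{1/p}$, and $F_j\to0$ in $H^{-1}$.

The weak limit $v$ of $u_j$ is nonnegative, while both $\mathcal E((u_j)_\pm)$ stay bounded below. By (T3), $u_j=v-B+o(1)$ with $v>0$ and $\mathcal E(v)<\Sigma$. Choose $B$ and $Z$ as in Lemma 4.1.

*Step 2: the negative part.* Let $w=(u_j)_-$, so that $|w-B|_N\to0$. As $\sigma_j\ge0$, the maximum principle on $\{u_j<0\}$ gives $w\le L^{-1}(w^p)$. Moreover,
$$w^p\le(2B)^p+(2|w-B|)^{p-1}w .$$
For $\frac n{n-2}<t<N$, the Hardy–Littlewood–Sobolev inequality yields $|w|_t\le C|B|_t+o(1)|w|_t$. So $|w|_t\le C\delta^{n/t-m}$. Interpolating with $L^N$ gives $|w-B|_t=o(\delta^{n/t-m})$ for all such $t$.

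Take $t=r$ and $t=(r-1)q$. Since $n-mr=1$, we obtain
$$\psi_-\sim\delta\int U^r,\qquad |w^{r-1}|_q\le C\delta,\qquad \int w^{r-1}Z\sim\frac\delta r\int U^r .$$
For the positive part, $\psi_+\to\int v^r>0$, the norm $|(u_j)_+^{r-1}|_q$ is bounded, and $\int(u_j)_+^{r-1}Z\to0$.

Consequently $\|F_j\|_{H^{-1}}\le C\sigma_j$ and $\int F_jZ=(\frac1r+o(1))\sigma_j$. Lemma 4.1 gives $(\frac1r+o(1))\sigma_j\le-c\delta^m$, a contradiction. ∎

## 5. Proof of Theorem B

Let $\mathcal S$ be the unit sphere of $H$ and $\mathcal S^c=\{u\in\mathcal S:I(u)\le c\}$. Let $\gamma$ denote the Krasnoselskii genus.

**Lemma 5.1.** *For some $c<2\Sigma$ we have $\gamma(\mathcal S^c)\ge n+2$ if $Y>0$, and $\gamma(\mathcal S^c)\ge n+1$ if $Y=0$.*

*Proof.* Identify a closed coordinate ball on which $\mathcal W\neq0$ with the unit ball $\mathbb B\subset\mathbb R^n$. Fix a small $\rho_0$. By (T2), there is a continuous function $\delta(\rho)$ such that $\varphi_{x,\rho}=B^\rho_{x,\delta(\rho)}$ satisfies $I<\Sigma$ for $x\in\mathbb B$ and $0<\rho\le\rho_0$.

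For $\xi=(x,t)\in K=\mathbb B\times[-1,1]$, put
$$v_\xi=\begin{cases}\varphi_{x,(1-t)\rho_0+t\rho_1},&t\ge0,\\ (1+t\chi_{-x,2\rho_1})\,\varphi_{x,\rho_0},&t\le0 .\end{cases}$$
As $\rho_1\to0$, $\chi_{-x,2\rho_1}\to0$ in $H^1$ uniformly in $x$. So for small $\rho_1$ we have $I(v_\xi)<\Sigma$ on $K$. By construction, $v_\xi\ge0$, and $v_\xi v_{-\xi}=0$ for $\xi\in\partial K$.

If $vv'=0$, Hölder's inequality gives $I(av-bv')\le I(v)+I(v')$. For $Y>0$, use the odd map
$$\partial(K\times[-1,1])\ni(\xi,\tau)\mapsto(1+\tau)v_\xi-(1-\tau)v_{-\xi}.$$
For $Y=0$, use the odd map $\partial K\ni\xi\mapsto v_\xi/|v_\xi|_p-v_{-\xi}/|v_{-\xi}|_p$, whose values satisfy $\int f(u)=0$. The domains are spheres of dimensions $n+1$ and $n$, so the Borsuk–Ulam theorem applies. ∎

Fix $c<\bar c<\hat c<2\Sigma$, with $c$ as in Lemma 5.1.

**An invariant set.** If $Y=0$, put $D=\emptyset$. If $Y>0$, define the $0$-homogeneous functions
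$$\mathcal I=\tfrac1n\log I,\qquad \Pi=\tfrac1r\log(\psi_+\psi_-)-\tfrac2N\log\mathcal E\ \in[-\infty,\infty).$$
Choose $\epsilon>0$ with $(1+2\epsilon)^{n/2}\bar c\le\hat c$ and $\epsilon\hat c\le\sigma_0$. For a large number $T$, let
$$D=\{u\in\mathcal S^{\bar c}:\mathcal I+\epsilon\Pi\le-T\},$$
and let $\partial D$ be the subset where equality holds. We have $\sup_D\psi_+\psi_-\to0$ as $T\to\infty$. For fixed $T$, both $\psi_\pm$ are bounded below on $\partial D\cup(\mathcal S^{\bar c}\setminus D)$.

For large $T$, the following two statements hold.

(i) *$\gamma(D)\le2$.* Consider a zero in $D$ of the odd map $u\mapsto(\psi_+-\psi_-,\ \mathcal E(u_+)-\mathcal E(u_-))$. There $|u|_2$ is small. Applying (T4) to $u_\pm$ gives $I(u)\ge2\Sigma-o(1)>\bar c$. So the map has no zero in $D$.

(ii) *$\|(\mathcal I+t\Pi)'(u)\|\ge\eta_0>0$ for $u\in\partial D$ and $t\in[0,\epsilon]$.* Otherwise take a sequence $(u_j,t_j)$ along which this derivative tends to zero. Rescale so that $(1+2t_j)\|u_j\|^2=\mathcal E(u_j)$. Then $\mathcal E(u_j)=(1+2t_j)^{n/2}I(u_j)\le\hat c$. Also $u_j$ solves (2) up to $o(1)$ in $H^{-1}$, with $\sigma=t_j\|u_j\|^2\le\sigma_0$. Since $r<N$, the quantities $\psi_\pm$ pass to the weak limit. That limit contradicts Proposition 4.2.

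At $u\in\partial D$, let $w$ be the element of least norm in the segment $[\nabla\mathcal I,\nabla(\mathcal I+\epsilon\Pi)]$. In the direction $-w/\|w\|$, both $\mathcal I$ and $\mathcal I+\epsilon\Pi$ decrease at rate at least $\eta_0$.

So for $0<\eta<\eta_0$, a partition of unity gives an odd locally Lipschitz vector field on $\mathcal S$, of norm at most $1$, whose flow has these properties:

* it does not increase $I$;
* it leaves $D$ forward invariant;
* it decreases $\mathcal I$ at rate at least $\eta/2$ at points of $\mathcal S^{\bar c}\setminus D$ where $\|\mathcal I'\|\ge\eta$.

**Counting.** We may assume that the set $\mathcal N$ of nodal solutions with energy below $2\Sigma$ is finite. For any level $0<c<\bar c$, put
$$A_\eta=\{u\in\mathcal S^{\bar c}\setminus D:\ |I(u)-c|\le\eta,\ \|\mathcal I'(u)\|\le\eta\}.$$
Let $u_j\in A_{\eta_j}$ with $\eta_j\to0$. By (T3), and the lower bound on $\psi_\pm$ when $Y>0$, a subsequence of $\sqrt c\,u_j$ behaves in one of two ways:

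* it converges weakly to some $w\in\mathcal N$, and $c\in\{\mathcal E(w),\mathcal E(w)+\Sigma\}$;
* $Y=0$, $c=\Sigma$, and it equals $\pm B_{x_j,\delta_j}+o(1)$.

Let $\mathcal C$ be the set of levels listed here. For small $\eta$, the set $A_\eta$ is empty if $c\notin\mathcal C$.

If $c\in\mathcal C$, choose one member of each pair $\pm w\in\mathcal N$. Sort the points of $\sqrt cA_\eta$ by the element of $\mathcal N\cup\{0\}$ to which they are $L^2$-close, and by the sign of the bubble when that element is $0$. For small $\eta$, this splits $A_\eta$ into two opposite sets at positive distance. So a closed uniform neighbourhood $O$ of $A_\eta$ has genus at most $1$.

Trajectories starting outside the interior of $O$ avoid $A_\eta$ for a fixed time. For small $\epsilon'>0$, the flow therefore maps $(\mathcal S^{c+\epsilon'}\cup D)\setminus\operatorname{int}O$ into $\mathcal S^{c-\epsilon'}\cup D$.

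By subadditivity of the genus, the function $c\mapsto\gamma(\mathcal S^c\cup D)$ jumps only at points of $\mathcal C$, and by at most one. For $Y>0$ it rises from at most $2$ to at least $n+2$. For $Y=0$ it rises from $0$ to at least $n+1$. In both cases at least $n$ levels have the form $\mathcal E(w)$ or $\mathcal E(w)+\Sigma$. Hence $\mathcal N$ contains at least $n/2$ pairs. ∎

## 6. Theorem C: reduction to finite dimensions

A simply connected closed LCF manifold is conformal to the sphere [Ku], where the theorem is Ding's [Di]. So assume $\pi_1(M)\ne1$. Then $Y<S$ [Sc, SY].

Let $k$ be large. Put $\lambda=1$ if $Y>0$, and $\lambda=k^{3-n}$ if $Y=0$. We solve $Lu=\lambda f(u)$, so that $\lambda^{m/2}u$ solves (1). Set
$$J(u)=\tfrac12\|u\|^2-\tfrac\lambda N\mathcal E(u),\qquad J_0=Y^{n/2}/n .$$
Constants are independent of $k$. They may depend on a large constant $C_0$, fixed in Section 7. Orthogonal complements are taken in $L^2$.

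### 6.1 Background functions

*Case $Y>0$.* The set $\mathcal K$ of positive solutions of energy $Y^{n/2}$ is nonempty and compact in $C^\infty$, since $Y<S$. Let $E$ be the span of enough of the first eigenfunctions of $L$ that $J''(v)$ is coercive on $E^\perp$ for all $v\in\mathcal K$. Put
$$H_v=\mathbb Rv\oplus E^\perp,\qquad E_v=H_v^\perp=E\cap v^\perp .$$
For $v\in\mathcal K$, the form $J''(v)$ is negative on $v$, so it is nondegenerate on $H_v$. By the implicit function theorem,
$$\mathcal V=\{v\text{ near }\mathcal K:\ Lv-v^p\in E_v\}$$
is a finite-dimensional manifold of smooth positive functions. Its tangent space $T_v\mathcal V$ is complementary to $H_v$. Thus the $L^2$ pairing of $E_v$ with $T_v\mathcal V$ is uniformly nondegenerate.

On $\mathcal V$ we have $\|v\|^2=\mathcal E(v)$. Hence $J\ge J_0$, with equality exactly on $\mathcal K$. Inside a fixed compact neighbourhood of $\mathcal K$ in $\mathcal V$, let $\mathcal V_k=\{J-J_0<C_0k^{3-n}\}$. These sets shrink to $\mathcal K$. Since $J-J_0$ is smooth and nonnegative on $\mathcal V$, we have $|d(J|_{\mathcal V})|^2\le C(J-J_0)$ on $\mathcal V_k$.

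*Case $Y=0$.* Let $E_v$ be the constants, let $H_v=E_v^\perp$, and let $\mathcal V_k$ be the set of constants in $(C_0^{-1},C_0)$.

In both cases, for $v\in\mathcal V_k$,
$$e_v:=Lv-\lambda v^p\in E_v,\qquad |e_v|\le Ck^{-3/2}. \tag{3}$$
For bounded $F$, the equation $(L-\lambda f'(v))\phi=F+e$ has a unique solution $(\phi,e)\in H_v\times E_v$. The usual parametrix construction gives
$$|\phi(x)|\le C\int d(x,\cdot)^{2-n}|F|,\qquad |e|\le C|F|_1. \tag{4}$$

### 6.2 The approximate solution

Take $g_x$ flat near $x$, with $\Lambda_x(x)=1$ and $d\Lambda_x(x)=0$. Let $\Gamma_x=\kappa\Lambda_x|y|^{2-n}$ be the local fundamental solution of $L$, where $\kappa^{-1}=(n-2)|S^{n-1}|$.

Let $G_x=G(x,\cdot)$ be the symmetric Green function, with $LG_x=\mathrm{Dirac}_x-\iota$. Here $\iota=0$ if $Y>0$, and $\iota=1/\mathrm{Vol}(M)$ if $Y=0$. The difference $G_x-\Gamma_x$ is smooth in both variables near the diagonal.

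Indices run over $\mathbb Z/k$, and $|i-j|$ is the cyclic distance. Parameters $(v,a_i,x_i)$ are *admissible* if
$$v\in\mathcal V_k,\qquad C_0^{-1}<k^{n-2}a_i<C_0,\qquad d(x_i,x_j)>\frac{|i-j|}{C_0k}\quad(i\ne j).$$
Define $\delta_i$ by $a_i=\lambda^{-m/2}A\delta_i^m$. Then $\delta_i\asymp\delta:=\lambda^{1/2}k^{-2}$. With $\rho$ small and fixed, put
$$\mathcal U_i=\lambda^{-m/2}\Lambda_{x_i}U_{\delta_i}(y),\qquad P_i=a_iG_{x_i}+\chi_{x_i,\rho}(\mathcal U_i-a_i\Gamma_{x_i}),$$
$$P=\sum_iP_i,\qquad W=v-P .$$
Let $d_i=d(x_i,\cdot)$. Near $x_i$ we have $L\mathcal U_i=\lambda\mathcal U_i^p$. Moreover,
$$|\mathcal U_i-a_i\Gamma_{x_i}|\le Ca_i\delta^2d_i^{-n}\quad(d_i\ge\delta),\qquad LP_i=\lambda\chi_{x_i,\rho}\,\mathcal U_i^p-\iota a_i+O(a_i\delta^2). \tag{5}$$
In the first bound, each derivative in space or in $x_i$ costs a factor $d_i^{-1}$, and $a_i\partial_{a_i}$ costs nothing.

Let $D_i$ be disjoint balls of radius $c/k$ about the points $x_i$. The separation condition gives $\sum_{j\ne i}(kd_j)^{-2}\le C$ wherever $x_i$ is a nearest centre. Hence, outside the balls, $|P|\le C\sum_j(kd_j)^{2-n}\le C$. Also $|P|_1\le Ck^{3-n}$.

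On $D_i$ we have $\mathcal U_i\ge c$. Write $W=-\mathcal U_i+h_i$ there, and put $\bar h_i=v-\sum_{j\neq i}a_jG_{x_j}$. By (5),
$$|h_i|+k^{-1}|\nabla h_i|+|Lh_i|\le C,\qquad |h_i-\bar h_i|+k^{-1}|\nabla(h_i-\bar h_i)|\le Ck^{-2}. \tag{6}$$

We use the weights
$$\Theta_i=\frac{\delta^2(1+kd_i)^{6-n}}{(\delta+d_i)^4},\qquad\Theta=\sum_i\Theta_i,\qquad\omega=\sum_i(\delta+d_i)^2\Theta_i .$$
On $D_i$, $\Theta\asymp\lambda\mathcal U_i^{p-1}$. Off $D_i$, $\Theta_i\asymp\lambda(kd_i)^{2-n}$. Radial integration and the separation condition give
$$\int d(x,\cdot)^{2-n}\Theta\le C\omega(x),\qquad \omega\le Ck^{-2}+C\big(1+\min_id_i/\delta\big)^{-2}, \tag{7}$$
$$\int\Theta\le Ck^{3-n}\lambda,\qquad \int_{D_i}\Theta\le Ck^{-n},\qquad\int\Theta\omega\le Ck^{1-n}. \tag{8}$$
Also $\omega^p=o(\Theta)$ uniformly. Indeed, $\omega\le Ck^{-2}\Theta$ on the balls, and $\omega\le C\min(k^{-2},\Theta)$ off them.

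Put $e_W=e_v+\iota\sum a_i\in E_v$ and $\mathcal R=LW-\lambda f(W)-e_W$. Expanding about $-\mathcal U_i$ on $D_i$, and about $v$ elsewhere, gives
$$|\mathcal R|+\lambda|f'(W)-f'(v)|\le C\Theta. \tag{9}$$
Finally, let $\mathcal Z_{i\alpha}=\delta_i^{-2}\chi(|y|/\delta_i)Z_\alpha(y/\delta_i)$ for $0\le\alpha\le n$, in the coordinates at $x_i$. Their span does not depend on the choice of frames.

### 6.3 The reduced functional

**Lemma 6.1.** *For large $k$ and admissible parameters, there is $\phi\in H_v$, of class $C^1$ in the parameters and orthogonal to all $\mathcal Z_{i\alpha}$, such that $u=W+\phi$ satisfies*
$$Lu-\lambda f(u)=\sum c_{i\alpha}\mathcal Z_{i\alpha}+e,\qquad e\in E_v. \tag{10}$$
*Moreover $|\phi|\le C\omega$, $|c_{i\alpha}|\le C$ and $|e-e_W|\le Ck^{3-n}\lambda$.*

*Proof.* Under the same constraints on $\phi$, consider the linear problem
$$(L-\lambda f'(W))\phi=F+\sum c_{i\alpha}\mathcal Z_{i\alpha}+e',\qquad e'\in E_v .$$
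Put $\|F\|_*=\sup|F|/\Theta$ and $X=|\phi|_\infty+\max|c_{i\alpha}|$. Since $|\mathcal Z_{i\alpha}|\le C\Theta_i$, estimates (4) and (7)–(9) give
$$|\phi|\le C(X+\|F\|_*)\,\omega,\qquad|e'|\le C(X+\|F\|_*)\,k^{3-n}\lambda .$$

We claim that $X\le C\|F\|_*$. Suppose instead that $X=1$ and $\|F\|_*\to0$ along a sequence $k\to\infty$. By (7), there is an index $i$ such that either some $|c_{i\alpha}|\ge\frac12$, or $|\phi|\ge\frac12$ at a point within $C\delta$ of $x_i$.

Rescale about $x_i$ by $\delta_i$. We get a nontrivial limit $(\phi,c_\alpha)$ on $\mathbb R^n$ with
$$-\operatorname{div}\nabla\phi-pU^{p-1}\phi=\sum c_\alpha\chi Z_\alpha,\qquad\int\chi Z_\alpha\phi=0,\qquad|\phi|\le C(1+|y|)^{-2}.$$
Iterating the Newtonian representation improves the decay, so $\phi$ has finite energy. Testing with $Z_\alpha$ gives $c_\alpha=0$. Then (T1) gives $\phi=0$, a contradiction.

The Fredholm alternative now solves the linear problem, with $|\phi|\le C\|F\|_*\omega$. We apply this to
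$$F=-\mathcal R+\lambda\big[f(W+\phi)-f(W)-f'(W)\phi\big].$$
On a ball $\{|\phi|\le C_1\omega\}$, the bracket is Lipschitz from the norm $\sup|\phi|/\omega$ to $\|\cdot\|_*$. Its Lipschitz constant is $O(\sup\omega^p/\Theta)=o(1)$. The contraction principle gives $\phi$, and the implicit function theorem gives the $C^1$ dependence. ∎

Define
$$\mathcal F(v,a,x)=J(W+\phi)-k\lambda^{-m}\Sigma/n,\qquad F_0=\sum_ia_iv(x_i)-\frac12\sum_{i\ne j}a_ia_jG(x_i,x_j).$$

**Lemma 6.2.**

1. *$\mathcal F=J(v)+F_0+O(k^{3/2-n})$.*
2. *$\partial(\mathcal F-J(v)-F_0)=O(k^{1-n})$, where $\partial$ is $a_i\partial_{a_i}$, a unit derivative in $x_i$, or (if $Y=0$) $\partial_v$.*
3. *At a critical point of $\mathcal F$, we have $Lu=\lambda f(u)$.*

*Proof.* Let $\eta$ be a standard cutoff for $D_i$, equal to $1$ on the half ball. Let $h$ satisfy the first bound in (6). Green's formula gives
$$\lambda\int\eta h\,\mathcal U_i^p=a_ih(x_i)+\int(\mathcal U_i-a_i\Gamma_{x_i})L(\eta h).$$
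Here $L(\eta h)$ is $O(1)$ on the half ball. It is $O(k^2)$ on the remaining annulus, where (5) applies. Hence, with $\eta$ and $h$ frozen under differentiation,
$$\lambda\int\eta h\,\mathcal U_i^p=a_ih(x_i)+O(k^{-n}),\qquad\lambda\int\eta h\,\partial(\mathcal U_i^p)=\partial\big(a_ih(x_i)\big)+O(k^{1-n}). \tag{11}$$
In the first formula, $\eta$ may be replaced by the indicator function of $D_i$.

*Part 1.* By (3), $\int PLv=\lambda\int v^pP+O(k^{3/2-n})$.

Off the balls, $\frac1N(|W|^N-v^N)=-v^pP+O(P^2)$. The integral of $P^2$ there is at most
$$Ck^{-n}\sum_{i,j}(1+|i-j|)^{4-n}=O(k^{1-n}).$$
By (5), the integral of $|PLP|$ there is also $O(k^{1-n})$.

On $D_i$ we have
$$P=\mathcal U_i+v-h_i,\qquad LP=\lambda\mathcal U_i^p+O(1),\qquad \tfrac1N|W|^N=\tfrac1N\mathcal U_i^N-\mathcal U_i^ph_i+O(\mathcal U_i^{p-1}).$$
Also $\int_{D_i}(1+\mathcal U_i+\mathcal U_i^{p-1})=O(k^{-n})$ and $\lambda\int_{D_i}\mathcal U_i^N=\lambda^{-m}\Sigma+O(k^{-n})$. Using (11), we get
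$$J(W)=J(v)+k\lambda^{-m}\Sigma/n+\tfrac12\sum a_i(v+h_i)(x_i)+O(k^{3/2-n}).$$
By (6), $\frac12\sum a_i(v+h_i)(x_i)=F_0+O(k^{1-n})$.

Finally, $J'(u)\phi=0$ and $J'(W)\phi=\int\mathcal R\phi$. Hence $|J(u)-J(W)|\le C\int(\Theta\omega+\omega^{p+1})=O(k^{1-n})$.

*Part 2.* Let $\partial$ act on $a_i$ or $x_i$. Differentiating the constraints on $\phi$ and using (10) gives
$$\partial\mathcal F=-\int e\,\partial P_i-\sum_{j,\alpha}c_{j\alpha}\int\mathcal Z_{j\alpha}\,\partial P_i-\sum_\alpha c_{i\alpha}\int\phi\,\partial\mathcal Z_{i\alpha}. \tag{12}$$
We have $|\partial P_i|_1\le Ck^{2-n}$, $|\mathcal Z_{j\alpha}|_1\le C\delta^{n-2}$ and $|\partial\mathcal Z_{i\alpha}|_1\le C\delta^{n-3}$. On $D_j$ with $j\ne i$, $|\partial P_i|\le Ck|i-j|^{2-n}$. On $D_i$, $\partial(P_i-\mathcal U_i)=O(a_i)$. Also $\int_{D_i}|\partial\mathcal U_i|\le Ck^{1-n}$. Therefore
$$\partial\mathcal F=-\int(Lu-\lambda f(u))\,\eta\,\partial\mathcal U_i+O(k^{1-n}).$$
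On $D_i$,
$$Lu-\lambda f(u)=(L-\lambda f'(\mathcal U_i))\phi-\lambda f'(\mathcal U_i)h_i+O(1).$$
The operator $L-\lambda f'(\mathcal U_i)$ annihilates $\partial\mathcal U_i$. So the $\phi$ term contributes only $\int\phi\,[L,\eta]\partial\mathcal U_i=O(k^{-2}\cdot k^3\cdot k^{-n})$. By (11) and (6),
$$\partial\mathcal F=\partial\big(a_i\bar h_i(x_i)\big)+O(k^{1-n})=\partial F_0+O(k^{1-n}).$$

Now vary $v$ in a unit direction $\dot v$. If $Y>0$, write $\phi=tv+\phi^\perp$ with $\phi^\perp\in E^\perp$; then $t=O(\int\omega)=o(1)$. If $Y=0$, put $t=0$. With $\bar c=\max|c_{i\alpha}|$, (10) gives
$$\partial_{\dot v}\mathcal F=(1+t)\int e\,\dot v+O(k\delta^{n-2}\bar c). \tag{13}$$
For $Y=0$ we have $\int e_W=\partial_v(J(v)+F_0)$ and $|e-e_W|\le Ck^{6-2n}$. This finishes part 2.

*Part 3.* Use (12) with $\partial=a_i\partial_{a_i}$ and $\partial=\delta_i\partial_{x_i}$. The matrix $a_i^{-1}\int\mathcal Z_{i\alpha}\partial\mathcal U_i$ tends to an invertible diagonal matrix. All other terms are $O(a_i|e|+\delta^{n-2}\bar c)$, and $\delta^{n-2}=o(a_i)$. So $\bar c\le C|e|$ at a critical point. By (13), $|e|\le o(1)\bar c$. Hence all multipliers vanish. ∎

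## 7. Theorem C: a critical point of the reduced functional

Put $s=n-2\ge4$ and $\zeta=\sum_{l\ge1}l^{-s}$. Write $\langle\cdot\rangle$ for the average over $i\in\mathbb Z/k$, and $|\cdot|$ for the associated Euclidean norm on sequences.

Distances now refer to $g_v=v^{4/s}g$. Let $\ell(v)$ be the least length of a noncontractible loop. It is continuous in $v$ and is realized by a closed geodesic.

### 7.1 A discrete model

In a flat chart where $g_v=w^{4/s}dy^2$, we have $d(0,y)^2=(w(0)w(y))^{2/s}|y|^2+O(|y|^4)$. Hence, near the diagonal,
$$\frac{G(x,x')}{v(x)v(x')}=\kappa\, d(x,x')^{-s}+O(d^{2-s}),$$
and the error has gradient $O(d^{1-s})$. Put $b_i=\kappa k^sa_iv(x_i)$, $d_i^l=d(x_i,x_{i+l})$, and
$$\Phi=\langle b_i\rangle-\sum_{1\le l\le\sqrt k}\big\langle b_ib_{i+l}(kd_i^l)^{-s}\big\rangle .$$
Lemma 6.2 yields
$$\widetilde F:=\kappa k^{n-3}(\mathcal F-J_0)=\kappa k^{n-3}(J(v)-J_0)+\Phi+O(k^{-3/2}). \tag{14}$$
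Each $b_i$- or $x_i$-derivative of the error is $O(k^{-2})$. The omitted terms with $l>\sqrt k$ obey these bounds because $\sum_{l>\sqrt k}l^{-s}=O(k^{-3/2})$ and $\sum_{l>\sqrt k}l^{-s-1}=O(k^{-2})$.

Define
$$\nu(v)=\kappa k^{n-3}(J(v)-J_0)+\frac{\ell(v)^s}{4\zeta}.$$
If $Y>0$, let $v_*$ minimize $\nu$ on the compact neighbourhood of $\mathcal K$ chosen above. If $Y=0$, then $\nu=c_1v^2-c_2v^N$ with $c_1,c_2>0$ independent of $k$; let $v_*$ be its nondegenerate maximum point. In both cases $\nu_*=\nu(v_*)$ is bounded.

Let $\ell=\sum d_i^1$ be the length of the geodesic polygon with vertices $x_i$. Define $\bar b,\tau,\sigma,\varepsilon$ by
$$\bar b=\frac{\ell^s}{2\zeta},\qquad b_i=\bar b(1+\tau_i),\qquad d_i^1=\frac\ell k(1+\sigma_i),\qquad\varepsilon=\ell-\ell(v).$$
Then $\langle\sigma\rangle=0$. Put $R=k^{-2/3}$. Let $\mathcal D$ be the compact set of parameters whose polygon is noncontractible (so $\varepsilon\ge0$) and which satisfy
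$$|\tau|^2+|\sigma|^2+\varepsilon+|\nu(v)-\nu_*|\le R^2. \tag{15}$$
We will repeatedly use $k^{-3/2}+R/k=o(R^2)$ and $kR^2=o(1)$. In particular, a sequence of norm $O(R)$ is uniformly $o(1)$.

Two vertices cut the polygon into two arcs. One of these arcs, closed up by a minimizing segment, is noncontractible. So $d(x_i,x_j)$ is at least the length of the shorter arc minus $\varepsilon$. It follows that all of $\mathcal D$ is admissible for a suitable fixed $C_0$ and all large $k$.

Fix $\gamma_0>0$ so small that arcs with at most $\gamma_0k$ sides lie well within the convexity radius. For $l\le\gamma_0k$, let $\Delta_i^l=d_i^1+\dots+d^1_{i+l-1}-d_i^l$. Replacing $\lfloor k/l\rfloor$ consecutive such arcs by chords preserves the homotopy class, so it saves length at most $\varepsilon$. Averaging over the starting vertex gives
$$0\le\Delta_i^l\le\varepsilon,\qquad\sum_i\Delta_i^l\le\frac{k\,\varepsilon}{\lfloor k/l\rfloor}. \tag{16}$$

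Let $\sigma_i^l=(\sigma_i+\dots+\sigma_{i+l-1})/l$. By (16), for $l\le\sqrt k$,
$$kd_i^l=\ell\,l\,(1+\sigma_i^l-\beta_i^l),\qquad\beta^1=0,\qquad0\le\beta_i^l=o(1),\qquad\langle\beta^l\rangle\le(1+o(1))\frac\varepsilon\ell .$$
In the Taylor expansion of $\Phi$, the terms linear in $\tau$ and $\sigma$ cancel. We get
$$\Phi=\frac{\ell^s}{4\zeta}-\frac{\bar b}{2\zeta}\Big[Q(\tau,\sigma)+s\sum_{2\le l\le\sqrt k}l^{-s}\langle\beta^l\rangle\Big]+o(R^2), \tag{17}$$
where
$$Q(\tau,\sigma)=\sum_{l\ge1}l^{-s}\Big\langle\tau_i\tau_{i+l}-s(\tau_i+\tau_{i+l})\sigma_i^l+\tfrac{s(s+1)}2(\sigma_i^l)^2\Big\rangle .$$
The excess length gains
$$\frac{\ell^s-\ell(v)^s}{4\zeta}=\frac{\bar b}{2\zeta}\,s\zeta\,\frac\varepsilon\ell+o(R^2).$$
The $\beta$ terms lose at most the same expression with $s\zeta$ replaced by $s(\zeta-1)$. Hence
$$\widetilde F\ge\nu(v)+\frac{\bar b}{2\zeta}\Big[\frac{s\varepsilon}\ell-Q(\tau,\sigma)\Big]+o(R^2), \tag{18}$$
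with equality up to $o(R^2)$ when $\varepsilon=0$.

**Lemma 7.1.** *On $\{(\tau,\sigma):\langle\sigma\rangle=0\}$, the eigenvalues of $Q$ are bounded and bounded away from zero, uniformly in $k$.*

*Proof.* Use the discrete Fourier transform. The constant mode of $\tau$ has eigenvalue $\zeta$. For a frequency $\theta\in[-\pi,\pi]\setminus\{0\}$, put
$$h(\theta)=\sum_{l\ge1}\frac{1-\cos l\theta}{l^{s+2}},\qquad w=|e^{\mathrm i\theta}-1| .$$
The corresponding Hermitian $2\times2$ block has diagonal entries $h''$ and $s(s+1)h/w^2$. Its off-diagonal entries have modulus $s|h'|/w$. All entries are bounded, and the determinant is
$$-\frac{s(s+1)(h'^2-2hh'')+s(s-1)h'^2}{2w^2}.$$
On $(0,\pi)$,
$$-h'''=\sum_l l^{1-s}\sin l\theta\ge\Big(1-\sum_{l\ge2}l^{-2}\Big)\sin\theta>0 .$$
So $(h'^2-2hh'')'=-2hh'''>0$, and $h'^2-2hh''>0$ on $(0,\pi]$. The determinant is therefore negative there. It is even in $\theta$, and tends to $-s(s-1)\zeta^2/2$ as $\theta\to0$. ∎

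Let $z'$ be the orthogonal projection of $(\tau,\sigma)$ onto the positive spectral space of $Q$. Put $z=z'$ if $Y>0$, and $z=(z',v-v_*)$ if $Y=0$. This is a smooth function near $\mathcal D$. By (18) and Lemma 7.1, there is $c_*>0$ with
$$\widetilde F-\nu_*\ge c_*\big(|\tau|^2+|\sigma|^2+\varepsilon+|\nu(v)-\nu_*|\big)-C|z|^2+o(R^2). \tag{19}$$

### 7.2 Sliding the vertices

Let $t_i^l$ be the unit vector at $x_i$ pointing to $x_{i+l}$. Vectors at these two points are compared by parallel transport along the chord.

**Lemma 7.2.** *At each point of $\mathcal D$ there are unit vectors $T_i$ at $x_i$ such that, uniformly for $l\le\sqrt k$,*
$$\big\langle|T_i-t_i^l|^2\big\rangle\le ClR^2,\qquad|T_{i+l}-T_i|=o(l/k).$$

*Proof.* Consider a small triangle $x,x',x''$, with unit directions $t',t''$ at $x$ towards $x',x''$. Convexity of $d(\cdot,x'')$ gives
$$d(x,x')+d(x',x'')-d(x,x'')\ge\tfrac12d(x,x')|t'-t''|^2. \tag{20}$$
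By (16) and the pigeonhole principle, some $l_0\in[\gamma_0k/4,\gamma_0k/2]$ satisfies $\sum_i(\Delta_i^{l_0}-\Delta_i^{l_0-1})\le C\varepsilon$. Put $T_i=t_i^{l_0}$.

Summing (20) over the triangles $x_i,x_{i+1},x_{i+l_0}$ gives $\langle|T_i-t_i^1|^2\rangle\le C\varepsilon$. The triangles $x_i,x_{i+1},x_{i+l}$ and (16) give $\langle|t_i^l-t_i^1|^2\rangle\le Cl\varepsilon$. This proves the first bound.

Now consider the long chord from $x_i$ to $x_{i+l_0}$. By (20) and (16), $|t_i^l-T_i|^2\le Ck\varepsilon=o(1)$. At the other end, let $\theta$ be the angle between the chord and $t^l_{i+l_0}$. Taylor's formula for $d(x_i,\cdot)$ and (16) give $1-\cos\theta\le C(k\varepsilon+l/k)=o(1)$.

So replacing $i$ by $i+l$ moves both endpoints by $O(l/k)$, in directions within $o(1)$ of the chord. The chord has length comparable to $1$. Its initial direction is a smooth function of its endpoints, whose covariant derivative vanishes for motions along the chord. This proves the second bound. ∎

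**Lemma 7.3.** *At each point of $\mathcal D$ there is a tangent vector $X$ with*
$$X|z|^2=2|z|^2+o(R^2),\qquad X\widetilde F\le-c|z|^2+o(R^2).$$

*Proof.* Write $z'=(\dot\tau,\dot\sigma)$. Since $\langle\dot\sigma\rangle=0$, there are numbers $\xi_i=O(R)$ with $k(\xi_{i+1}-\xi_i)=\ell\dot\sigma_i$. Define
$$Xv=0,\qquad Xb_i=\bar b\,\dot\tau_i,\qquad Xx_i=\xi_iT_i .$$
Put $\theta_i^l=|T_i-t_i^l|$. The first variation formula gives
$$Xd_i^l=(\xi_{i+l}-\xi_i)\big(1-\tfrac12(\theta_i^l)^2\big)+\xi_{i+l}\Big[(T_{i+l}-T_i)\cdot(t_i^l-T_i)-\tfrac12|T_{i+l}-T_i|^2\Big].$$
By Lemma 7.2, $X(kd_i^l)=\ell\,l\,(\dot\sigma_i^l+\varrho_i^l)$, where
$$|\varrho_i^l|\le o(1)(\theta_i^l)^2+o(R)(\theta_i^l+l/k).$$
Hence $\langle|\varrho_i^l|\rangle=o(lR^2)$, and the sequence $\varrho^1$ has norm $o(R)$. It follows that $X\ell=o(R^2)$ and $X(\tau,\sigma)=z'+o(R)$.

Now differentiate the definition of $\Phi$ and expand the result as in (17). The first-order terms again cancel. The terms containing $\varrho$ total $o(R^2)$, because $\sum l^{1-s}<\infty$. Every other term containing $\beta$ has a factor $\dot\tau$ or $\dot\sigma$, which is uniformly $o(1)$; so these terms are also $o(R^2)$. Writing $Q(\cdot\,;\cdot)$ for the polar form, we obtain
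$$X\Phi=-\frac{\bar b}\zeta\,Q\big((\tau,\sigma);z'\big)+o(R^2)=-\frac{\bar b}\zeta\,Q(z')+o(R^2).$$
The error in (14) contributes $O(R/k)=o(R^2)$. This proves the lemma for $Y>0$.

If $Y=0$, add the vector $(v-v_*)\partial_v$, taken at fixed $x$ and $\tau$. It leaves $z'$ unchanged. Along it, $a_i$ is proportional to $v$ and $F_0$ is proportional to $v^2$. By (17), $\kappa k^{n-3}F_0=\ell(v)^s/(4\zeta)+O(R^2)$. So, by Lemma 6.2(2), the added contribution to $X\widetilde F$ is
$$(v-v_*)\big(\nu'(v)+O(1/k)\big)\le-c(v-v_*)^2+o(R^2).\qquad∎$$

### 7.3 Conclusion

Fix a small $\vartheta>0$, take $k$ large, and set
$$\mathcal B=\mathcal D\cap\{|z|\le\vartheta R\}\cap\{\widetilde F\le\nu_*+c_*R^2/2\}.$$
By (19), inequality (15) is strict on $\mathcal B$. So $\mathcal B$ is a compact subset of the interior of $\mathcal D$.

The map $z:\mathcal B\to\{|z|\le\vartheta R\}$ has a continuous section. To construct it, take $v=v_*$ if $Y>0$, and take the value of $v$ prescribed by $z$ if $Y=0$. Set $(\tau,\sigma)=z'$. Place the vertices on a fixed shortest noncontractible geodesic of $g_{v_*}$, with $x_0$ fixed and spacing given by $\sigma$. Then $\varepsilon=0$, and the equality case of (18) gives $\widetilde F\le\nu_*+o(R^2)$.

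Suppose that $\widetilde F$ has no critical point in $\mathcal B$. By Lemma 7.3 and a partition of unity, there is a smooth vector field $X$ near $\mathcal B$ such that
$$X\widetilde F<0\ \text{ on }\mathcal B,\qquad X|z|^2>0\ \text{ on }\mathcal B\cap\{|z|=\vartheta R\}.$$
By compactness, every trajectory leaves $\mathcal B$ in finite time. It can leave only through $\{|z|=\vartheta R\}$, and it does so transversally. Hence the exit map is continuous. Composing the section, the exit map and $z$ gives a retraction of a finite-dimensional ball onto its boundary. This is impossible.

So $\mathcal F$ has an admissible critical point. By Lemma 6.2(3), $\lambda^{m/2}u$ solves (1). We have $u(x_i)<0$, while $|u-v|_1\to0$ and $v\ge c>0$. So $u$ changes sign. The energy of the solution is
$$\mathcal E(\lambda^{m/2}u)=n\lambda^mJ(u)=Y^{n/2}+k\Sigma+o(1).$$
This proves Theorem C, and with it Theorem A. ∎
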